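\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}{Problem}

\begin{document}

\title[Double Recurrence Along Polynomial Orbits]{Double Recurrence Along Polynomial Orbits: Commuting Transformations and Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T,S$ be commuting, invertible, measure-preserving transformations of a probability space $(X,\mu)$, and let $P$ be any polynomial with integer coefficients. We prove that for $f,g\in L^\infty(X)$ the averages
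\[
\frac1N\sum_{n\le N}T^{P(n)}f\cdot S^{P(n)}g
\]
converge almost surely, and that the same holds when $n$ runs over the primes. The case $S=T^{-1}$, $P(n)=n^2$ solves a problem of Fornal and Krause. The general case answers Bergelson's question for two commuting transformations and equal polynomials.

The proof combines degree lowering, trace energies under the heat flow, and exponential sums over curves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns bilinear ergodic averages whose two orbits follow the same polynomial. By a \emph{system} we mean a probability space $(X,\mu)$ with two commuting, invertible, measure-preserving transformations $T,S$. We write $Tf:=f\circ T$, and $p_n$ is the $n$th prime.

Bourgain proved almost sure convergence for the averages of $T^{P(n)}f$ in \cite{B1}, and for those of $T^{an}f\cdot T^{bn}g$ in \cite{B2}. Fornal and Krause \cite{FK} extended the second result to prime times, and to other weights whose Fourier coefficients at $a/q$ decay like $q^{o(1)-1}$. The squares only give decay $q^{-1/2}$, and Problem~4 of \cite{FK} asks whether convergence survives. It does.

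\begin{theorem}[Special Case]
For $f,g\in L^\infty(X)$, the averages
\[
\frac1N\sum_{n\le N}T^{n^2}f\cdot T^{-n^2}g
\]
converge almost surely.
\end{theorem}

Our main result allows any polynomial, at integer or prime times, and does not require the two transformations to be powers of a single one.

\begin{theorem}\label{t:main}
Let $(X,\mu,T,S)$ be a system, let $P\in\Z[\cdot]$, and let $f,g\in L^\infty(X)$. Then
\[
\frac1N\sum_{n\le N}T^{P(n)}f\cdot S^{P(n)}g
\qquad\text{and}\qquad
\frac1N\sum_{n\le N}T^{P(p_n)}f\cdot S^{P(p_n)}g
\]
converge almost surely.
\end{theorem}

Some remarks are in order.
\begin{enumerate}
\item Taking $P(n)=n$ and two powers of one transformation recovers \cite{B2} and \cite[Theorem 1.2]{FK}. Neither result is used below.
\item By H\"older's inequality and the maximal inequalities of \cite{B1,Tr}, the theorem extends to $f\in L^p$, $g\in L^q$ with $1/p+1/q<1$.
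\item If $P(0)=0$ and $E$ is measurable, then for almost every $x\in E$ the set $\{n:T^{P(n)}x\in E,\ S^{P(n)}x\in E\}$ has a density, and it is positive. Indeed, the part of $E$ where the density vanishes is null by the recurrence theorem of \cite{BL1}.
\end{enumerate}

\subsection{History}
Bergelson \cite{Ber} asked whether the averages of $\prod_iT_i^{P_i(n)}f_i$ converge almost surely for commuting $T_i$ and arbitrary integer polynomials $P_i$. This is now part of the Furstenberg--Bergelson--Leibman conjecture \cite{BL2}. Norm convergence is due to Walsh \cite{W}. For polynomials of distinct degrees, pointwise convergence was proved by Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}, following Krause, Mirek and Tao \cite{KMT}; see \cite{KMTT} for prime times. Those proofs localize each function near rational frequencies, which is impossible when the polynomials coincide.

For linear orbits, recent preprints of OpenAI treat triple averages of one transformation, and longer averages for mixing transformations \cite{OA2,OA3}. Another proves variation bounds for the triangular Hilbert transform \cite{OA1}, the singular integral that corresponds to two commuting transformations. The energy $\tr\Sigma^{3/2}$, the trace inequality and the use of the heat flow in \S\ref{s:anal} are adapted from that work. Convergence of the averages of $T^nf\cdot S^ng$ is a short step from this method, and we include it as Corollary \ref{c:linear}. Earlier, Durcik, Kova\v c, \v Skreb and Thiele \cite{DKST} bounded the norm variation of these averages, and \S\ref{s:large} builds on their telescoping argument. At a single scale, the pattern in Theorem \ref{t:main} was studied by Kravitz, Kuca and Leng \cite{KKL1,KKL2}. Our \S\ref{s:minor} follows their strategy, which rests on Peluse's degree lowering \cite{Pel}.

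\subsection{Proof Overview}
Consider the scales $N$ with $\log N$ roughly equal to $J$. There are about $J$ lacunary scales of this size, so errors of size $J^{-2}$ can be summed. At this accuracy we replace the distribution of $P(n)$ by its major arc model, a truncated product of local densities. For the squares, the factor at $p$ is essentially $1+(\frac{\cdot}{p})$. The model is unbounded, it is not Gowers uniform, and its period is far larger than $N$. The main task is to remove its factors with a gain in the maximal norm.

For the primes $p\le J^{0.6}$ the period is small, and we can pass to progressions. We arrange many progressions in a random square array, in which $f$ is shared along rows and $g$ along columns. A trace energy shows that few entries can jump at scales that differ from all the others in their row and column. Thus the maximizing scale may be taken from a short list attached to a row or to a column. For such lists the Hardy--Littlewood inequality suffices.

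For the primes $p>J^{0.6}$ we bound the variation in norm and apply the Rademacher--Menshov inequality. The relevant multi-frequency energy need not be monotone in the scale. For denominators up to $J^{1.1}$ we restore monotonicity using a random modulus. For larger denominators we control the defect by a second trace energy. In both ranges, square-root cancellation over curves beats the loss.

\subsection{Structure}
Notation is fixed in \S\ref{s:prelim}. The arithmetic and analytic tools are in \S\ref{s:arith} and \S\ref{s:anal}. In \S\ref{s:open} we reduce Theorem \ref{t:main} to three estimates, which are proved in \S\ref{s:minor}, \S\ref{s:small} and \S\ref{s:large}.

\subsection{Open Problems}
Our arguments leave the following untouched.

\begin{problem}[Non-Proportional Polynomials]
Do the averages of $T^{n^2}f\cdot S^{n^2+n}g$ converge almost surely? After \cite{KMPWW} and Theorem \ref{t:main}, non-proportional pairs of equal degree are what remains of Bergelson's question for two transformations.
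\end{problem}

\begin{problem}[Three Transformations]
Does Theorem \ref{t:main} hold for three commuting transformations and $P(n)=n^2$?
\end{problem}

\section{Preliminaries}\label{s:prelim}

\subsection{General Notation}
We may assume that $P$ has degree $d\ge1$ and, after inverting $T$ and $S$, that its leading coefficient $a_d$ is positive. Functions called $f$ or $g$ are $1$-bounded. For $\nu\in\ell^1(\Z)$ put
\[
A_\nu=A_\nu(f,g):=\sum_v\nu(v)\,T^vf\cdot S^vg,\qquad \widehat\nu(\xi):=\sum_v\nu(v)e(v\xi),
\]
where $e(t):=e^{2\pi it}$. For periodic $w$ we instead write $\widehat w(\theta):=\EE_vw(v)e(-\theta v)$ and $\|w\|_1:=\EE_v|w(v)|$. The denominator of $\theta\in\mathbb Q/\Z$ is $q_\theta$.

For a function $\kappa$ on $\R$ we write $\kappa_L(u):=L^{-1}\kappa(u/L)$. The heat kernel is
\[
\gamma^a(u):=(4\pi a)^{-1/2}e^{-u^2/4a},\qquad \partial_a\gamma^a=(\gamma^a)''.
\]
By Poisson summation, its Fourier series $\widehat{\gamma^a}(\xi)$ is positive and decreasing in $a$.

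Fix $1<\lambda\le2$ and $0\le\varphi\in C_c^\infty(0,1)$ of integral one. Let $\phi\in C_c^\infty(0,\infty)$ be the push-forward of $\varphi$ under $t\mapsto a_dt^d$. With $N:=L^{1/d}$, set
\[
\sigma_L[\vartheta]:=\frac1N\sum_n\varphi(n/N)\vartheta(n)\,\delta_{P(n)}.
\]
We write $\sigma_L$ for $\sigma_L[1]$ in the \emph{integer case}, and for $\sigma_L[\Lambda]$ in the \emph{prime case}, where $\Lambda$ is the von Mangoldt function. Constants $c,C>0$, and those implicit in $\lesssim$, may depend on $P,\varphi,\lambda$ and on fixed exponents, but never on the system.

\subsection{Organizing Parameters}\label{ss:param}
The main parameter $J$ is large, and $o(1)$ refers to $J\to\infty$. We set
\[
Q:=J^{0.6},\qquad W:=\prod_{p\le Q}p^{\lceil J^{0.05}\rceil},\qquad K:=\exp\exp\sqrt{\log J},
\]
\[
\mathcal L_J:=\{L\in\lambda^{\mathbb N}:J^{0.99}<\log L\le J\}.
\]
Thus $|\mathcal L_J|\lesssim J$ and $\log K=J^{o(1)}$, while $K$ eventually exceeds $\exp(\log^CJ)$ for every $C$. Let $\mathcal Z$ be the set of $q\le\exp(J^{0.7})$ with no prime factor above $K$. A quantity is \emph{negligible} if it is $O(\exp(-J^{0.75}))$.

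\subsection{Two Reductions}\label{ss:red}
Our estimates are uniform over systems, and it suffices to prove them for finitely many scales at a time. By Calder\'on's principle \cite{C}, we may therefore take $X=(\Z/M)^2$ with the two coordinate shifts, where $M$ is as large and as divisible as we like.

We also pass to progressions. Let $\kappa$ be a fixed Schwartz function, let $m$ and $\|w\|_\infty$ be $\exp(O(J^{0.7}))$, and let $\log L\ge J^{0.98}$. For $0\le r<m$, the average with kernel $\kappa_L\cdot m\one_{r+m\Z}\cdot w$ differs negligibly from
\[
A_{\kappa_{L/m}\cdot w(m\,\cdot\,+r)}(T^rf,S^rg),\quad\text{formed in the system }(X,\mu,T^m,S^m).
\]
Thus an $m$-periodic factor $w'$ can be removed from a weight at the cost $\|w'\|_1$.

\section{Arithmetic Essentials}\label{s:arith}

Let $n$ be uniform in $\Z/q$ in the integer case, and in $(\Z/q)^\times$ in the prime case. Put
\[
w^{[q]}(v):=q\,\PP\big(P(n)\equiv v\bmod q\big),
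\]
and let $w_q$ be the part of $w^{[q]}$ whose frequencies have denominator exactly $q$. Then $w_q$ is real and multiplicative in $q$, and $w^{[q]}=\sum_{q'\mid q}w_{q'}$. We write $w_{\le K}:=\sum_{q\le K}w_q$. Define a multiplicative function by
\[
H(p):=p^{1/2},\qquad H(p^k):=p^{\max(1,\,k/3d)}\quad(k\ge2),
\]
and put $H(\theta):=H(q_\theta)$. Note that $H(q)\ge q^{1/3d}$.

\begin{lemma}\label{l:local}
For every prime $p$ we have $\|w_p\|_\infty\lesssim1$, and $\|w_{p^k}\|_1\lesssim H(p^k)^{-1}$ for $k\ge2$. For all $t_1,\dots,t_m$ and $q_\theta=p$,
\begin{equation}\label{e:curve}
\Big|\EE_u\,e(\theta u)\prod_{i\le m}w_p(u+t_i)\Big|\lesssim_mp^{-1/2}.
\end{equation}
In particular $\|\widehat{w_q}\|_\infty\lesssim q^{-1/4d}$.
\end{lemma}

\begin{proof}
For large $p$, each value of $P$ modulo $p$ has at most $d$ preimages, which gives the first bound. If $p^j\,\|\,P'(n)$, then Hensel's lemma shows that $P$ maps $n+p^{j+1}\Z_p$ uniformly onto a coset of $p^{2j+1}\Z_p$. This ball contributes nothing to $w_{p^k}$ when $2j+1<k$. Hence $\|w_{p^k}\|_1\le2\,\PP(p^{\lfloor k/2\rfloor}\mid P'(n))$. The second bound follows from the standard estimate $\PP(p^j\mid P'(n))\lesssim p^{-\max(1,j/d)}$ for $j\ge1$.

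For \eqref{e:curve} we may take $p$ large. Expand $w_p=w^{[p]}-1$. Up to $O(1/p)$, each term is $p^{-1}\sum e(\theta u)$, summed over a curve $\{P(n_i)=u+t_i,\ i\in I\}$ over $\mathbb F_p$. The curve has bounded degree, and $u$ is non-constant on each geometric component. The sum is therefore $O(p^{1/2})$ by Bombieri's theorem \cite{Bom}.
\end{proof}

These bounds are unaffected if $w_{p^k}(v)$ is replaced by $w_{p^k}(mv+r)$ with $p\nmid m$. The rest of this section, and \S\S\ref{s:small}--\ref{s:large}, use nothing else about $P$. We therefore suppress this substitution when passing to progressions.

\subsection{Correlations of Weights}
For $m\ge2$, $1$-bounded coefficients $c_{\mathbf q}$, and $\mathbf t=(0,t_2,\dots,t_m)$, define $R_\theta(\mathbf t)$ by
\begin{equation}\label{e:R}
\sum_{\mathbf q\in\mathcal Z^m}c_{\mathbf q}\prod_{i\le m}w_{q_i}(u+t_i)=\sum_\theta R_\theta(\mathbf t)e(\theta u).
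\end{equation}
The frequencies $\theta$ that occur are $\exp(-O(J^{0.7}))$-separated. Below, each of $t_2,\dots,t_m$ ranges over any interval of length at least $\exp(J^{0.8})$, or over a complete period.

\begin{lemma}\label{l:moment}
\emph{(a)} Suppose that $c_{\mathbf q}=0$ whenever the square of a prime divides two entries of $\mathbf q$. Then for $0<\epsilon<1$ and every even $r\ge9d/\epsilon$,
\[
\EE_{\mathbf t}\sup_\theta|H(\theta)^{1-\epsilon}R_\theta(\mathbf t)|^r\le J^{o(1)}.
\]
\emph{(b)} In general, $\EE_{\mathbf t}\sup_\theta H(\theta)^{1/10}|R_\theta(\mathbf t)|\le J^{o(1)}$.
\end{lemma}

\begin{proof}
(a) Bound the supremum by a sum and expand the $r$th power. The number of terms, their sizes and their periods are all $\exp(O(J^{0.7}))$. With negligible error we may thus average each term over a complete period, after which it factors over primes. Taking absolute values and dropping the coefficients gives an Euler product over $p\le K$.

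Suppose that the $p$-part of $\theta$ has denominator $p^k>1$. In each of the $r$ copies of $\mathbf q$, the largest exponent of $p$ is then $k$, and all others are at most $1$. By Lemma \ref{l:local}, these terms contribute $\lesssim p^kH(p^k)^{-\epsilon r}\le p^{-2k}$.

If the $p$-part of $\theta$ vanishes, all exponents are at most $1$. We must average a product of $r$ functions
\[
\rho_I(\mathbf t):=\EE_u\prod_{i\in I}w_p(u+t_i).
\]
These are bounded, and $\rho_\emptyset=1$. For $I\ne\emptyset$ they have mean zero, and for $|I|=1$ they vanish. For $|I|\ge2$,
\[
\EE_{\mathbf t}\rho_I^2=\EE_h\big(\EE_uw_p(u)w_p(u+h)\big)^{|I|}\lesssim\sum_\theta|\widehat{w_p}(\theta)|^4\lesssim1/p.
\]
So each Euler factor is $1+O(1/p)$, and the product is $(\log K)^{O(1)}$.

(b) Let $\mathbf u$ be the part of $\mathbf q$ made up of the primes whose square divides two entries. For fixed $\mathbf u$, the other factors form a sum of type (a), with coefficients $R'_\theta$ and moduli coprime to $\mathbf u$. The contribution of $\mathbf u$ to the supremum is at most
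\[
H(\operatorname{lcm}\mathbf u)^{1/10}\,\rho_{\mathbf u}(\mathbf t)\sup_\theta H(\theta)^{1/10}|R'_\theta(\mathbf t)|,\qquad \rho_{\mathbf u}(\mathbf t):=\EE_v\prod_i|w_{u_i}(v+t_i)|.
\]
By coprimality, the proof of (a) also applies with the weight $\rho_{\mathbf u}$, which contributes its mean $\prod_i\|w_{u_i}\|_1$. H\"older's inequality now gives the claim, since
\[
\sum_{\mathbf u}H(\operatorname{lcm}\mathbf u)^{1/10}\prod_i\|w_{u_i}\|_1\le\prod_p\big(1+O(p^{-1.9})\big)\lesssim1.\qedhere
\]
\end{proof}

The link with ergodic averages is as follows. Put $U:=TS^{-1}$, $F_t:=f\overline{T^tf}$ and $G_t:=g\overline{S^tg}$. By invariance and the spectral theorem for $U$,
\begin{equation}\label{e:spec}
\int T^ufS^ug\cdot\overline{T^{u+t}fS^{u+t}g}\,d\mu=\int U^uF_t\cdot G_t\,d\mu=\int e(u\xi)\,d\mu_t(\xi).
\end{equation}
Here $|\mu_t|\le\frac12(\mu_{F_t}+\mu_{\overline{G_t}})$, where the spectral measures on the right have mass at most one. The same identity holds for products of $m$ factors.

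\begin{cor}[Single Scale Estimate]\label{c:single}
Let $w=\sum_{q\in\mathcal Z,\,q\ge K_0}c_qw_q$ with $c_q\in[-1,1]$, and let $\log L\ge J^{0.9}$. For each $m\ge2$,
\[
\|A_{\phi_Lw}\|_{L^m}\le K_0^{-c_m}J^{o(1)}.
\]
\end{cor}

\begin{proof}
For even $m$, expand $\int|A_{\phi_Lw}|^m$ using \eqref{e:R} and \eqref{e:spec}. The Fourier transform in $u$ of $\prod_i\phi_L(u+t_i)$ is $O(L^{1-m}(1+L\|\xi\|)^{-2})$, and it vanishes unless $|\mathbf t|\lesssim L$. As the frequencies are separated, the integral is $\lesssim\EE_{\mathbf t}\sup_\theta|R_\theta|\le J^{o(1)}$.

By interpolation it remains to gain when $m=2$. The frequencies with $q_\theta>K_1$ contribute at most $K_1^{-c}J^{o(1)}$. Each of the other $O(K_1^2)$ frequencies contributes
\[
\sum_\alpha\widehat w(\alpha+\theta)\overline{\widehat w(\alpha)}\int A_{\phi_Le((\alpha+\theta)\cdot)}\overline{A_{\phi_Le(\alpha\cdot)}}\,d\mu.
\]
This is $O(\|\widehat w\|_\infty^2)=O(K_0^{-1/2d})$ by the large sieve, applied at each point. Take $K_1=K_0^{1/8d}$.
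\end{proof}

\subsection{Random Arrays}

\begin{lemma}\label{l:array}
Let $s\le(\log J)^{1/3}$, and suppose that every prime factor of $V$ exceeds $J^{1/2}$. There are random variables $x_1,\dots,x_s,y_1,\dots,y_s\in\Z/V$ such that every $x_a+y_b$ has density $w^{[V]}$, and
\[
|\EE\,e(\theta(x_a-x_{a'}))|,\ |\EE\,e(\theta(y_a-y_{a'}))|\le3J^{-1/8}
\]
for $a\ne a'$ and $0\ne\theta\in\frac1V\Z/\Z$.
\end{lemma}

\begin{proof}
Taking independent arrays at distinct primes, we may assume that $V=p^k$. Let $\beta:=\min(w^{[V]},w^{[p]})$. By Lemma \ref{l:local}, $0\le\beta\lesssim1$, and all Fourier coefficients of $\beta-1$ are $O(p^{-1/2})$. Let $\Pi$ be the measure with density $\prod_{a,b}\beta(x_a+y_b)$.

When we integrate over $x_a$ and $y_b$, replacing the factor $\beta(x_a+y_b)$ by $1$ costs at most $C^{s^2}p^{-1/2}$. Indeed, the other factors form a function of $x_a$ times a function of $y_b$. Fix $x_1,y_1$ and do this for all $a,b\ge2$. It follows that each sum $x_a+y_b$ has the same marginal under $\Pi$, with density between $(1-p^{-1/3})\beta$ and $(1+p^{-1/3})\beta$. Replacing all the factors shows that the characters in the statement have $\Pi$-integral at most $p^{-1/3}$ in modulus.

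Hence $(1-p^{-1/4})\Pi$ has mass at least $1-2p^{-1/4}$, and its marginal lies below $w^{[V]}$. Make up the deficit with constant arrays $x_a\equiv0$, $y_b\equiv v$.
\end{proof}

\section{Analytic Essentials}\label{s:anal}

\subsection{Trace Energies}
Let $Y$ be a matrix, let $\omega$ be a positive diagonal weight on its rows, and let $0<\alpha<1$. Put $\Sigma:=\omega^{1/2}YY^*\omega^{1/2}$ and consider
\[
\tr\Sigma^{1+\alpha}=\tr(Y^*\omega Y)^{1+\alpha}.
\]
This is smooth in $\omega$ and in any positive weights on the columns, because the rank does not depend on them. Let $\dot\omega$ be real and diagonal, and put $D:=\dot\omega\omega^{-1}$. From $x^\alpha=c\int_0^\infty\frac x{\zeta+x}\zeta^{\alpha-1}d\zeta$, the second derivative in the direction $\dot\omega$ is
\begin{equation}\label{e:hess}
\begin{split}
\mathcal H&=c_\alpha\int_0^\infty\tr\Big[\big((\zeta+Y^*\omega Y)^{-1}Y^*\dot\omega Y\big)^2\Big]\zeta^\alpha\,d\zeta\\
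&=c_\alpha\int_0^\infty\tr\Big[\Big(\frac\Sigma{\zeta+\Sigma}D\Big)^2\Big]\zeta^\alpha\,d\zeta.
\end{split}
\end{equation}
For Hermitian $D$, the quantity $\tr(BDB'D)$ is non-negative and increasing in $B,B'\succeq0$. So $\mathcal H\ge0$, and for fixed $\dot\omega$ we have two comparison principles:
\begin{itemize}
\item[(H1)] $\mathcal H$ decreases if we increase $\omega$, or add rows on which $\dot\omega=0$;
\item[(H2)] $\mathcal H$ increases with $YY^*$.
\end{itemize}
By homogeneity, these also apply to inequalities that hold up to a factor, with the loss of a power of that factor. Rows and columns play symmetric roles.

Now take three index sets, labelled by $v\in\Z/3$, with weights $\omega_v,\dot\omega_v$. Let $\mathbf F_v$ be a matrix with rows in the $v$th set and columns in the next. Put
\[
F_v:=\omega_v^{1/2}\mathbf F_v\omega_{v+1}^{1/2},\qquad E_v:=\tr(F_vF_v^*+F_{v-1}^*F_{v-1})^{3/2}.
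\]
Let $\mathcal H_v$ be the second derivative of $E_v$ in the direction $\dot\omega_v$, and let $D_v:=\dot\omega_v\omega_v^{-1}$. The following is a form of the trace inequality behind \cite{OA1}.

\begin{lemma}\label{l:trace}
$|\tr(D_0F_0D_1F_1D_2F_2)|\lesssim\max_v\|D_v\|\cdot(\mathcal H_0+\mathcal H_1+\mathcal H_2)$.
\end{lemma}

\begin{proof}
Take singular value decompositions of $F_0,F_1,F_2$, and list all the rank-one pieces in order of decreasing singular value. Expand the trace, and group the terms according to their earliest piece. A piece $s_i\mathbf u_i\mathbf v_i^*$ of $F_0$ contributes $s_i\mathbf v_i^*D_1F_1'D_2F_2'D_0\mathbf u_i$, where $F_1',F_2'$ consist of later pieces. Its modulus is at most
\[
\|D_2\|\,s_i\big(\|(F_1')^*D_1\mathbf v_i\|^2+\|F_2'D_0\mathbf u_i\|^2\big).
\]
Let $t_j$ and $\mathbf u_j'$ be the singular values and left singular vectors of $F_1$. Then
\begin{align*}
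\sum_is_i\|(F_1')^*D_1\mathbf v_i\|^2&\le2\sum_{i,j}\frac{s_i^2t_j^2}{s_i+t_j}|\langle D_1\mathbf v_i,\mathbf u_j'\rangle|^2\\
&=\frac2\pi\int_0^\infty\tr\Big(\frac{F_0^*F_0}{\zeta+F_0^*F_0}D_1\frac{F_1F_1^*}{\zeta+F_1F_1^*}D_1\Big)\zeta^{1/2}d\zeta\lesssim\mathcal H_1,
\end{align*}
since $x/(\zeta+x)$ is operator monotone. The other terms are symmetric.
\end{proof}

\subsection{Jumps in Arrays}
Let $\Phi$ be the Schwartz function on $\R$ with Fourier transform $(1+16\pi^2\xi^2)e^{-16\pi^2\xi^2}$.

\begin{proposition}\label{p:jump}
Let $R,s\ge1$, and let $L_i=L_0\lambda^i$, $0\le i\le i_{\max}$, with $L_0\ge Rs$. For $x\in X$ and $a,b\le s$, let $\mathcal I_{ab}(x)$ be a measurably chosen family of at most $R$ non-empty index intervals $[i,i')$. Suppose that, for each $x$, the intervals with a given $a$ are pairwise disjoint, and so are those with a given $b$. Then
\[
\int\EE_{a,b}\sum_{[i,i')\in\mathcal I_{ab}(x)}\big|A_{\phi_{L_i}-\Phi_{L_{i'}}}(f_b,g_a)(x)\big|\,d\mu(x)\lesssim R\,(Rs)^{-c}.
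\]
\end{proposition}

\begin{proof}
\emph{Step 1: Kernels.} Put $\dot\gamma:=(\gamma^1)'$ and $\psi:=\dot\gamma*\dot\gamma*\dot\gamma$. Then
\[
\Phi_L-\Phi_{L'}=32\int_L^{L'}(\dot\gamma*\psi)_\ell\,\frac{d\ell}\ell.
\]
As $\phi-\Phi$ has mean zero, a smooth cutoff to frequencies $\epsilon\lesssim|\xi|\lesssim1/\epsilon$ changes it by $O(\epsilon)$ in $L^1$. For each $\ell\in[\epsilon,\lambda\epsilon)$, division on the Fourier side writes the result as $(\eta*\psi)_\ell$, where $|\eta(\tau)|\lesssim_A\epsilon^{-O_A(1)}(1+|\tau|)^{-A}$. We average this representation over such $\ell$.

Linearize the absolute values by unimodular signs. Assign the sign of $[i,i')$ to $\ell\in[L_i,L_{i'})$ in the first representation, and to $\ell\in[\epsilon L_i,\epsilon L_{i+1})$ in the second. In either case we get $1$-bounded functions $h_{\ell,ab}(x)$, piecewise constant in $\ell$ with variation at most $2R$. For each $\ell$ and $x$, the array $(h_{\ell,ab}(x))$ has at most one non-zero entry in each row and column. We claim that
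\[
\mathcal T_\ell:=\int\EE_{a,b}\,h_{\ell,ab}\,A_{\psi_\ell(\cdot-\tau\ell)}(f_b,g_a)\,d\mu
\]
satisfies
\begin{equation}\label{e:T}
\int_1^\infty|\mathcal T_\ell|\,\frac{d\ell}\ell\lesssim(1+|\tau|)^C\varrho^{-1},\qquad\varrho:=s^{1/4}R^{-1/2}.
\end{equation}
Integrating in $\tau$ then bounds the expression in the proposition by $R(\epsilon+1/L_0)+\epsilon^{-C}\varrho^{-1}$, and we take $\epsilon=(Rs)^{-c}$.

\emph{Step 2: Traces.} Work on $(\Z/M)^2$ and periodize all kernels. Use the index sets $\{z\}$, $\{(x,a)\}$ and $\{(y,b)\}$, with matrices
\[
\mathbf F_0=g_a(x,-x-z),\qquad\mathbf F_1=\varrho\,h_{\ell,ab}(x,y),\qquad\mathbf F_2=f_b(-y-z,y).
\]
Weights on the last two sets always carry a factor $1/s$. A bar denotes the average over $(p_0,p_1,p_2)\in(\R/M\Z)^3$ with $p_0+p_1+p_2=0$. Put $B:=4+\tau^2$, $\omega_v:=\gamma^{B\ell^2}(\cdot-p_v)$, and
\[
\dot\omega_0:=\dot\gamma_\ell(\cdot-p_0+\tau\ell),\qquad\dot\omega_v:=\dot\gamma_\ell(\cdot-p_v)\quad(v=1,2).
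\]
Then $\|D_v\|\lesssim B^{1/2}$, and $-\varrho\mathcal T_\ell$ is the average of $\tr(D_0F_0D_1F_1D_2F_2)$.

From now on, form $E_v$ with the weight $\gamma^{\ell^2}(\cdot-p_v)$ at its own vertex, and with $\gamma^{4B\ell^2}(\cdot-p_j)$ at the other two. Let $\mathcal H^v_{jk}$ be its second derivatives with respect to the weights, in the directions given by their derivatives in $p_j$ and $p_k$. We have
\[
\gamma^{\ell^2}(\cdot+\tau\ell)\lesssim B^{1/2}\gamma^{B\ell^2},\qquad\gamma^{B\ell^2}\lesssim\gamma^{4B\ell^2}(\cdot-\tau\ell),
\]
and the same without the shifts. Apply Lemma \ref{l:trace} and then (H1) and (H2). For $v=0$, also move the centres to $(p_0-\tau\ell,p_1+\tau\ell,p_2)$. This gives
\begin{equation}\label{e:TH}
\varrho\,|\mathcal T_\ell|\lesssim B^C\ell^2\sum_v\overline{\mathcal H^v_{vv}}.
\end{equation}

\emph{Step 3: Monotonicity.} We write out $v=0$; this step is the same at each vertex. Put $t=\ell^2$ and $(b_0,b_1,b_2)=(1,4B,4B)$. On an interval where $h_\ell$ is constant, the heat equation gives
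\[
\partial_tE_0=\sum_jb_j\big(\partial_{p_j}^2E_0-\mathcal H^0_{jj}\big).
\]
Derivatives tangent to the plane average to zero. So each $\partial_{p_j}^2E_0$ has the same average as $\partial_{p_1}\partial_{p_2}E_0=\mathcal H^0_{12}$. Since $E_0$ is jointly convex in the two column weights, $2\mathcal H^0_{12}\le\mathcal H^0_{11}+\mathcal H^0_{22}$. Therefore
\[
\partial_t\overline{E_0}\le-\overline{\mathcal H^0_{00}}+\tfrac12\big(\overline{\mathcal H^0_{11}}+\overline{\mathcal H^0_{22}}\big).
\]
Let $E_{0j}$ be formed like $E_0$, using only the columns from vertex $j$. It depends on just two centres, so its derivatives in them average to zero. By (H1), its second derivative in the $j$th weight is at least $\mathcal H^0_{jj}$. Hence $\partial_t\overline{E_{0j}}\le-\overline{\mathcal H^0_{jj}}$, and
\begin{equation}\label{e:mono}
\partial_t\big(\overline{E_0}+\overline{E_{01}}+\overline{E_{02}}\big)\le-\overline{\mathcal H^0_{00}}.
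\end{equation}

\emph{Step 4: Changes of $h_\ell$.} Each of the nine energies has the form $\tr(ZZ^*)^{3/2}$. Row $i$ of $Z$ has squared norm $O(\omega(i))$, because $\varrho^2\le s$. In particular the energies are $O(1)$. A column $j$ in the block containing $h_\ell$ has squared norm $O(\omega(j)\varrho^2/s)$. The gradient in $Z$ is $3(ZZ^*)^{1/2}Z$. By Cauchy--Schwarz, its entries in that block are
\[
\lesssim\big(\omega(i)\omega(j)\big)^{1/2}\varrho s^{-1/2}.
\]
These bounds persist along the segment between two values of $h_\ell$. The average of $\omega(i)\omega(j)$ is $(sM)^{-2}$ at every scale. So the changes of $h_\ell$ alter the averaged energies by $O(\varrho^2s^{-1/2}R)=O(1)$ in total. Integrating \eqref{e:mono} gives $\int_1^\infty\overline{\mathcal H^v_{vv}}\,dt\lesssim1$, and \eqref{e:T} follows from \eqref{e:TH}.
\end{proof}

\begin{cor}\label{c:linear}
For periodic $w$, the averages $A_{\phi_Lw}$ converge almost surely as $L\to\infty$ in $\lambda^{\mathbb N}$.
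\end{cor}

\begin{proof}
Passing to progressions, it suffices to treat $w=1$ along $L_0\lambda^{\mathbb N}$. Suppose that convergence fails. Then there is $\delta>0$ such that, for every $R$, on a set of measure $\delta$ there are $R$ disjoint ranges $[i,j]$ with $L_i\ge R$ and $|A_{\phi_{L_i}}-A_{\phi_{L_j}}|\ge\delta$. We may take these indices bounded. Apply Proposition \ref{p:jump} with $s=1$, once to the intervals $[i,j+1)$ and once to $[j,j+1)$. This gives $\delta^2R\lesssim R^{1-c}$, which fails for large $R$.
\end{proof}

\subsection{A Multi-Frequency Energy}
Let $T,U$ be any commuting pair, and let $F_t$ and $\mu_{F_t}$ be as in \eqref{e:spec}. For a finite symmetric set $\Gamma\subset\mathbb Q/\Z$, put
\[
\mathcal E(a,b):=\sum_t\gamma^a(t)\sum_{\theta\in\Gamma}\int\widehat{\gamma^b}(\xi+\theta)\,d\mu_{F_t}(\xi).
\]
This is non-negative and decreasing in $b$.

\begin{lemma}\label{l:MF}
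Let $2\le a_1\le\dots\le a_n$ and $2\le b_1\le b_1'\le b_2\le\dots\le b_n'$, and let $\Gamma$ be $b_1^{-1/2}$-separated. For $0<\alpha<1$,
\[
\sum_i\big(\mathcal E(a_i,b_i)-\mathcal E(a_i,b_i')\big)\lesssim_\alpha
\begin{cases}1&\text{if $\Gamma$ is a group},\\ 1+|\Gamma|^{\alpha/2}\log^{1/2}(a_n/a_1)&\text{in general}.\end{cases}
\]
\end{lemma}

\begin{proof}
Since $\mathcal E(a_1,b_1)\lesssim1$, telescoping bounds the sum by
\begin{equation}\label{e:stair}
O(1)+\sum_{i<n}\int_{a_i}^{a_{i+1}}\partial_a\mathcal E(a,b_i')\,da.
\end{equation}
With $k(u):=\sum_{\theta\in\Gamma}e(\theta u)$ and $f_u:=f\overline{U^uf}$, we have
\[
\mathcal E(a,b)=\sum_u\gamma^b(u)k(u)\sum_t\gamma^a(t)\langle T^tf_u,f_u\rangle.
\]
If $\Gamma$ is a group then $k\ge0$. So $\mathcal E$ decreases in $a$, by the spectral theorem for $T$, and we are done.

In general, transfer to $(\Z/M)^2$, where $U$ shifts $y$, $T$ shifts $z$, and $M\Gamma=0$. Put
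\[
v_z(y):=\gamma^b(y-p')^{1/2}f(y,z),\qquad\Sigma:=\sum_z\gamma^a(z-p)v_zv_z^*,\qquad\dot\Sigma:=\partial_p\Sigma.
\]
Then $\mathcal E(2a,2b)=\EE_{p,p'}\sum_{y,y'}k(y-y')|\Sigma(y,y')|^2$. By the heat equation, its derivative in $a$ is
\[
-2\,\EE_{p,p'}\tr(\dot\Sigma Z),\qquad Z(y,y'):=k(y-y')\dot\Sigma(y,y').
\]
The modulates $e(\theta\cdot)v_z$, $\theta\in\Gamma$, form a Bessel family by the large sieve. So $Z$ has operator norm $O(a^{-1/2})$ and trace norm $O(|\Gamma|a^{-1/2})$.

Let $E(a,b):=\EE_{p,p'}\tr\Sigma^{1+\alpha}\lesssim1$. By \eqref{e:hess} and the heat equation, $E$ decreases in both variables. In an eigenbasis of $\Sigma$, with eigenvalues $x_i$,
\[
-\partial_aE\gtrsim\EE_{p,p'}\mathcal F,\qquad\mathcal F:=\sum_{x_i,x_j>0}|\dot\Sigma_{ij}|^2(x_i+x_j)^{\alpha-1}.
\]
Cauchy--Schwarz and H\"older's inequality for traces give
\[
|\tr(\dot\Sigma Z)|^2\le2\mathcal F\tr(Z^2\Sigma^{1-\alpha})\lesssim\mathcal F\,\big(\tr|Z|^{2/\alpha}\big)^\alpha\lesssim\mathcal F\,|\Gamma|^\alpha/a.
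\]
Both coordinates increase along the path in \eqref{e:stair}, so the total decrease of $E$ along it is $O(1)$. Cauchy--Schwarz in $a$ finishes the proof.
\end{proof}

\section{The Opening: Reduction to Three Estimates}\label{s:open}

Let $w^\flat:=\sum w_q$, summed over the $q\le K$ with no prime factor $p\le Q$.

\begin{proposition}[Minor Arcs]\label{p:minor}
For $L\in\mathcal L_J$ we have $\|A_{\sigma_L-\phi_Lw_{\le K}}\|_{L^2}\lesssim J^{-2}$.
\end{proposition}

\begin{proposition}[Small Primes]\label{p:small}
Suppose that $V\mid W$, that all prime factors of $V$ exceed $J^{1/2}$, and that $\log L_0\ge J^{0.98}$. Then
\[
\Big\|\sup_{i\ge0}|A_{\phi_{L_0\lambda^i}(w^{[V]}-1)}|\Big\|_{L^1}\lesssim(\log J)^{-c}.
\]
\end{proposition}

\begin{proposition}[Large Primes]\label{p:large}
We have
\[
\Big\|\max_{L\in\mathcal L_J}|A_{\phi_Lw^{[W]}(w^\flat-1)}|\Big\|_{L^2}\lesssim J^{-c}.
\]
\end{proposition}

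\begin{proof}[Proof of Theorem \ref{t:main} Assuming These Propositions]
Let $J_l:=\exp(0.99^{-l})$, and let $W_l$ be the corresponding value of $W$. The sets $\mathcal L_{J_l}$ partition the large elements of $\lambda^{\mathbb N}$.

The $Q$-smooth part of any $q\le K$ divides $W$. So $w^{[W]}w^\flat-w_{\le K}$ is a sum of distinct $w_q$ with $q\in\mathcal Z$ and $q>K$. Corollary \ref{c:single} and Propositions \ref{p:minor} and \ref{p:large} therefore give
\begin{equation}\label{e:first}
\Big\|\max_{L\in\mathcal L_{J_l}}|A_{\sigma_L}-A_{\phi_Lw^{[W_l]}}|\Big\|_{L^1}\lesssim J_l^{-c}.
\end{equation}
Write $W_l=W'V$, where $W'$ consists of the primes dividing $W_{l-1}$ and $V$ of the others. Lemma \ref{l:local} gives $\|w^{[W']}-w^{[W_{l-1}]}\|_1\lesssim J_l^{-1}$. Passing to progressions modulo $W'$ and applying Proposition \ref{p:small}, we obtain
\begin{equation}\label{e:second}
\Big\|\sup_{L\in\lambda^{\mathbb N},\ \log L>J_{l-1}}|A_{\phi_L(w^{[W_l]}-w^{[W_{l-1}]})}|\Big\|_{L^1}\lesssim(\log J_l)^{-c}.
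\end{equation}
Both bounds are summable in $l$. Hence
\[
\Big\|\limsup_{L\in\lambda^{\mathbb N}}|A_{\sigma_L}-A_{\phi_Lw^{[W_l]}}|\Big\|_{L^1}\to0\qquad(l\to\infty).
\]
By Corollary \ref{c:linear}, $A_{\sigma_L}$ converges almost surely along $\lambda^{\mathbb N}$.

For large $N$, the Ces\`aro average of length $N$ is within $O(\|\varphi-\one_{[0,1]}\|_{L^1}+\lambda-1)$ of one of these averages, with an absolute constant. In the prime case this holds for the $\Lambda$-weighted average, by the prime number theorem. Letting $\lambda\to1$ and $\varphi\to\one_{[0,1]}$ along a sequence shows that the Ces\`aro averages are almost surely Cauchy. Summation by parts passes from the weight $\Lambda$ to the times $p_n$.
\end{proof}

\section{Minor Arcs}\label{s:minor}

In this section we prove Proposition \ref{p:minor}. The kernels are supported in $[0,CL]$. So, at the cost of a constant, we may take $X=G^2$, where $G=\Z/M$ and $M=10\lceil CL\rceil$.

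A quantity is \emph{tame} if it is at most $\exp(\log^{O(1)}J)$, and \emph{large} if the reciprocal of its modulus is tame. A set is large if its density is. We write $\|F\|_{a,b}$ for the box norm with $a$ differences in $x$ and $b$ differences in $y$. Thus $\|F\|_{a,b}^{2^{a+b}}$ is the mean of the corresponding multiplicative derivative $\Delta_hF$, and $\|F\|_{a,b}\le\|F\|_{L^{2^{a+b}}}$.

\subsection{Preparations}
In the prime case we first approximate $\Lambda$. Let $\Lambda_K:=\prod_{p\le K}\frac p{p-1}\one_{p\nmid n}$. For $J\le K_0\le K$, let $\Lambda^{K_0}$ be the Heath-Brown approximant. It is a combination of the characters $e(an/q)$, $q\le K_0$, with $1$-bounded coefficients, and its mean square is $O(\log K_0)$. By \cite{Leng,LSS} and \cite[\S4]{KMTT}, for all $k$ and $A$,
\[
\|\Lambda-\Lambda_K\|_{U^k[N]}\lesssim_{k,A}\log^{-A}N,\qquad\|\Lambda_K-\Lambda^{K_0}\|_{U^k[N]}\lesssim_kK_0^{-c_k}.
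\]
PET induction, as in the proof of \cite[Lemma 3.5]{FHK}, gives
\[
\|A_{\sigma_L[\vartheta]}\|_{L^2}\lesssim\|\vartheta\|_{U^k[N]}+N^{-c}\|\vartheta\|_{\ell^\infty[N]}
\]
for some $k=k(d)$. It thus suffices to bound $A_\nu$, where
\[
\nu:=\sigma_L[\vartheta]-\phi_Lw_{\le K},\qquad\vartheta=1\text{ or }\vartheta=\Lambda_K.
\]
Call a measure on $G$ \emph{basic} if it is uniform, or equals $\sigma_L[e(\alpha\,\cdot)]$ with $q_\alpha$ tame. We use three properties of $\nu$. Each holds for all $f,g$ and every fixed $m$.
\begin{itemize}
\item[(N1)] $\|A_\nu\|_{L^m}\le J^{o(1)}$.
\item[(N2)] For tame $K_0\ge J$, the function $A_\nu(f,g)$ is within $K_0^{-c_m}$ in $L^m$ of a combination of functions $A_{\sigma}(f',g')$, with $\sigma$ basic and coefficients of total size $O(K_0^2)$.
\item[(N3)] $\|\widehat\nu\|_\infty\lesssim K^{-c}$.
\end{itemize}
Property (N1) follows from Corollary \ref{c:single}. For (N2), replace $w_{\le K}$ by $w_{\le K_0}$ and $\Lambda_K$ by $\Lambda^{K_0}$. Then expand $\phi_Lw_{\le K_0}$ in characters of $G$, and absorb $e(\theta v)=e(\theta(x+v))e(-\theta x)$ into $f$ and $g$. Property (N3) is the usual consequence of Weyl's inequality and the major arc asymptotic. In the prime case one first uses the fundamental lemma of the sieve to approximate $\Lambda_K$ by a divisor sum of level $N^{o(1)}$.

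We need the following case of \cite[Theorem 1.1]{KKL1}.

\begin{theorem}[Kravitz--Kuca--Leng]\label{t:KKL}
There is $k=k(d)\ge2$ with the following property. If $\sigma$ is basic, $|F|\le1$, and $|\langle F,A_\sigma(f,g)\rangle|\ge\delta\ge N^{-c}$, then $\|F\|_{k,k}\gtrsim\delta^{O(1)}$.
\end{theorem}

The cited theorem gives control, with polynomial bounds, by box norms along the leading coefficients of a polynomial pattern. We apply it to $(P(n),0,n)$ and $(0,P(n),0)$, with the third coordinate carrying $e(\alpha n)$. Partial summation and a smooth partition of $G^2$ give the form above. When $\sigma$ is uniform or $d=1$, Cauchy--Schwarz already suffices.

\subsection{Frequencies Cannot Vary}
A nilsequence $\Psi(n)=F(\mathsf g(n)\Gamma)$ on $\mathsf G/\Gamma$ is \emph{tame} if it has degree $O(1)$, dimension $\log^{O(1)}J$, and tame complexity and Lipschitz norm. A real polynomial $\sum_j\alpha_jn^j$ is \emph{$N$-major} if, for some tame $q\ge1$, each $N^j\|q\alpha_j\|$ with $j\ge1$ is tame. We use the following results.
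\begin{itemize}
\item[(I1)] \cite[Theorem 1.2]{LSS} A $1$-bounded function with a large Gowers norm of fixed order has large correlation with a tame nilsequence.
\item[(I2)] \cite{Leng} Suppose that $\Psi$ is tame, that $\mathsf G$ has step at most $k$, and that $F$ has a vertical frequency $\xi$ of tame height on the $k$th term $\mathsf G_{(k)}$ of the lower central series. If $N\ge\exp(J^{1/2})$ and $\EE_{n\le N}\Psi(n)$ is large, then there are at most $\dim\mathsf G$ horizontal characters $\eta_i:\mathsf G\to\R$ of tame height with the following properties. Each $\eta_i\circ\mathsf g$ is $N$-major, and $\xi$ vanishes on $k$-fold commutators of elements of $\mathsf G':=\bigcap_i\ker\eta_i$.
\end{itemize}
We also use the Fourier expansion and factorization lemmas in the appendices of these two papers. Their bounds preserve tameness.

\begin{lemma}\label{l:WW}
Let $\sigma$ be basic, let $F:G\to\mathbb C$ be $1$-bounded, let $B\subset G$, and let $\psi:G\to\frac1M\Z/\Z$. If
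\[
\EE_x\one_B(x)\Big|\sum_v\sigma(v)F(x+v)e(\psi(x)v)\Big|
\]
is large, then $\psi$ is constant on a large subset of $B$.
\end{lemma}

\begin{proof}
For uniform $\sigma$ this follows from Parseval's identity. Otherwise, remove the absolute values using a function $u$ with $|u|=\one_B$. By Cauchy--Schwarz,
\[
F^*(x):=\sum_v\sigma(v)u(x-v)e(\psi(x-v)v)
\]
has large $L^2$ norm. Now $F^*(-x-y)=A_\sigma(f,g)(x,y)$, where
\[
f(x,y)=u(-x-y)e(\psi(-x-y)x),\qquad g(x,y)=e(-\psi(-x-y)x).
\]
So $F^*$ has a large Gowers norm by Theorem \ref{t:KKL}, and (I1) applies. Pigeonholing removes the wraparound, the cutoff $\varphi$ and the twist $e(\alpha n)$. We find a tame nilsequence $\Psi$ and a large set of $x\in B$, represented in $[-M,M]$, for which
\begin{equation}\label{e:nil}
\frac1N\sum_{n\in I_x}\Psi(x+P(n))e(\psi(x)P(n))\quad\text{is large}.
\end{equation}
Here each $I_x\subset[N]$ is a progression.

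Parametrize $I_x$ by $an+b$, and put $\tilde P(n):=x+P(an+b)$. Its $j$th coefficient is an integer, bounded by a tame multiple of $N^{d-j}$. For a real polynomial $R$ of bounded degree it follows that
\begin{equation}\label{e:comp}
R\circ\tilde P\text{ is $N$-major}\quad\Longrightarrow\quad R\text{ is $L$-major}.
\end{equation}
To see this, examine the coefficients of $n^{dj}$ in decreasing order of $j$.

We now lower the step $k$ of $\Psi$ while keeping \eqref{e:nil}. Suppose that $k\ge2$. By Fourier expansion and pigeonholing, we may assume that $\Psi$ has a vertical frequency $\xi$. Apply (I2) to \eqref{e:nil} for one value of $x$, on $\mathsf G\times\R$ and with the sequence $(\mathsf g\circ\tilde P,\psi(x)\tilde P)$. This gives characters $(\eta_i,m_i)$. If some $m_i$ is non-zero, say $m_1$, replace each $\eta_i$ by $m_1\eta_i-m_i\eta_1$. In either case, the joint kernel $\mathsf G'$ of the $\eta_i$ is the projection of the joint kernel in $\mathsf G\times\R$. So $\xi$ vanishes on $\mathsf G'_{(k)}$, and each $\eta_i\circ\mathsf g$ is $L$-major by \eqref{e:comp}.

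The factorization lemma writes $\mathsf g$ as a product of a slowly varying sequence, a polynomial sequence in $\mathsf G'$, and a periodic rational sequence, all with tame bounds. Freeze the outer factors on tamely many progressions covering $[-2M,2M]$. Since $\mathsf G'$ is normal, $\Psi$ is then approximated on each progression by a tame nilsequence on $\mathsf G'/\mathsf G'_{(k)}$, to any prescribed tame accuracy. The condition that $x+P(n)$ lie in one of these progressions splits into tamely many progressions in $n$. Pigeonholing gives \eqref{e:nil} with step $k-1$.

When $k=1$ we may take $\Psi=e(R)$ for a fixed polynomial $R$. By Weyl's inequality and \eqref{e:comp}, $R(v)+\psi(x)v$ is $L$-major. This leaves tamely many possible values for $\psi(x)\in\frac1M\Z/\Z$.
\end{proof}

\subsection{Degree Lowering}

\begin{lemma}\label{l:lower}
Let $D=A_\nu(f,g)$, and fix $a\ge0$ and $b\ge2$. If $\|D\|_{a,b}$ is large, then so is $\|D\|_{a+1,b-1}$.
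\end{lemma}

\begin{proof}
Let $h=(h_1,\dots,h_r)$, with $r=a+b-2$, consist of $a$ differences in $x$ and $b-2$ in $y$. Then
\[
\|D\|_{a,b}^{2^{a+b}}=\EE_{h,x}\|\Delta_hD(x,\cdot)\|_{U^2}^4.
\]
By (N1) and Parseval's identity, there are a large set $\mathcal G$ of pairs $(h,x)$ and frequencies $\beta(h,x)$ such that
\begin{equation}\label{e:good}
\EE_y\Delta_hD(x,y)e(\beta(h,x)y)\quad\text{is large for }(h,x)\in\mathcal G.
\end{equation}
Hence $\EE_{h,x,y}\,u(h,x)e(\beta(h,x)y)\Delta_hD(x,y)$ is large, for some $u$ with $|u|=\one_{\mathcal G}$.

In this last average, replace $D$ by a sufficiently close approximant from (N2), which is tamely bounded. By pigeonholing, we may take the one factor that depends on all the $h_i$ to be $A_\sigma(f',g')$, with $\sigma$ basic. Expand that factor, and apply Cauchy--Schwarz in each $h_i$ to remove the others. For a large set of $(h^0,h^1)$ we find that
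\[
\EE_{x,y}\sum_v\sigma'(v)\,\tilde u(x)e(\psi(x)y)\tilde f(x+v,y)\tilde g(x,y+v)
\]
is large. Here $\sigma'$ is basic, $\tilde f$ and $\tilde g$ are $1$-bounded, and
\[
\psi(x)=\sum_{\omega\in\{0,1\}^r}(-1)^{|\omega|}\beta(h^\omega,x),\qquad|\tilde u(x)|=\prod_\omega\one_{\mathcal G}(h^\omega,x).
\]
Substitute $y=z-x-v$ and fix a good value of $z$. Lemma \ref{l:WW}, with $F(x)=\tilde f(x,z-x)$, shows that $\psi$ is constant on a large part of the support of $\tilde u$.

Thus $\psi(x)=\psi(x')$ and $(h^0,x)\in\mathcal G$ for a large set of $(h^0,h^1,x,x')$. Fixing $h^1$ and $x'$, we obtain a large subset of $\mathcal G$ on which
\[
\beta(h,x)=\beta_0(h)+\sum_{i=1}^r\beta_i(h,x),
\]
with $\beta_i$ independent of $h_i$ for $i\ge1$.

Now return to \eqref{e:good}, which concerns $D$ itself. Put
\[
D_{h,x}(y):=\Delta_hD(x,y)\,e\Big(\sum_{i\ge1}\beta_i(h,x)y\Big).
\]
Then $\EE_{h,x}|\EE_yD_{h,x}(y)e(\beta_0(h)y)|^2$ is large. By Cauchy--Schwarz, so is
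\[
\EE_{h,x,x'}|\langle D_{h,x},D_{h,x'}\rangle|^2.
\]
Expand this as an average over $x,x',y,y'$ and $h$. The phases, and all but four of the factors $D$, are each independent of some $h_i$. The Gowers--Cauchy--Schwarz inequality in $h$, with H\"older's inequality and (N1), bounds the average by $J^{o(1)}\|D\|_{a+1,b-1}^4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:minor}]
Suppose that $D=A_\nu(f,g)$ has $\|D\|_{L^2}\ge J^{-2}$. By (N2), $|\langle D,A_\sigma(f',g')\rangle|\ge J^{-O(1)}$ for some basic $\sigma$. By (N1), truncating $D$ at height $J$ changes it by $O_{A,m}(J^{-A})$ in $L^m$. So Theorem \ref{t:KKL} shows that $\|D\|_{k,k}$ is large. Repeated use of Lemma \ref{l:lower}, with the coordinates interchanged, makes $\|D\|_{1,2k-1}$ large.

Next, observe that
\[
\|D\|_{1,b}^{2^{b+1}}=\EE_{x'}\big\|D(x,y)\overline{D(x',y)}\big\|_{0,b}^{2^b}.
\]
Suppose that this is large. Replace the second factor using (N2), and fix $x'$. We get a $1$-bounded $u(y)$ with $\|uD\|_{0,b}$ large. But $uD=A_\nu(uf,g)$, so Lemma \ref{l:lower} makes $\|uD\|_{1,b-1}$ large if $b\ge2$.

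Iterating, we find $f'$ such that $\|A_\nu(f',g)\|_{0,1}$ is large. On the other hand, for any $u=u(x)$ the spectral theorem gives
\[
\Big|\int u\,A_\nu(f',g)\,d\mu\Big|=\Big|\sum_v\nu(v)\int U^vf'\cdot ug\,d\mu\Big|\le\|\widehat\nu\|_\infty\|u\|_{L^2}.
\]
So $\|A_\nu(f',g)\|_{0,1}\lesssim K^{-c}$ by (N3). As $K$ is not tame, this is a contradiction.
\end{proof}

\section{Small Primes}\label{s:small}

We now prove Proposition \ref{p:small}. Write $w:=w^{[V]}$ and $L_i:=L_0\lambda^i$, with $0\le i\le i_{\max}$. Work on $(\Z/M)^2$ with $V\mid M$. Split each coordinate into consecutive intervals of length $V$, labelled by capital letters. This partitions the space into square blocks $(X,Y)$. A \emph{row} of a block is obtained by fixing $y$, and a \emph{column} by fixing $x$.

\subsection{Scales Attached to Rows}

\begin{lemma}\label{l:row}
Let $\kappa\in\{\phi,\Phi\}$. Suppose that $j(x,y)$ is constant on each row of each block, or on each column of each block. Then
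\[
\EE_{x,y}|A_{\kappa_{L_{j(x,y)}}(w-1)}(x,y)|\lesssim J^{-c}.
\]
\end{lemma}

\begin{proof}
By symmetry we consider rows. Up to a negligible error,
\[
A_{\kappa_L(w-1)}(x,y)=\sum_Z\kappa_{L/V}(Z-X-Y)\,\Psi(x,y,Z),
\]
where
\[
\Psi(x,y,Z):=\EE_{z\in Z}(w-1)(z-x-y)f(z-y,y)g(x,z-x).
\]
Expand $\EE_{x\in X}|\Psi|^2$ over $z,z'\in Z$, using the coefficients $R_\theta(t)$ of $(w-1)(u)\cdot(w-1)(u+t)$ from \eqref{e:R}. By Parseval's identity in $z$, the term $\theta=0$ is at most $\|\widehat{w-1}\|_\infty^2\lesssim J^{-c}$. The remaining terms total at most
\[
\Theta(X,Z,y):=\EE_{z,z'\in Z}\Big|\sum_{\theta\ne0}R_\theta(z'-z)e(\theta(z-y))\,\EE_{x\in X}e(-\theta x)g(x,z-x)\overline{g(x,z'-x)}\Big|.
\]
This depends on $y$ only modulo $V$. By Parseval's identity and Lemma \ref{l:moment}(b),
\[
\EE_{y\bmod V}\Theta(X,Z,y)\le\EE_t\sup_{\theta\ne0}|R_\theta(t)|\lesssim J^{-c}.
\]
Therefore
\[
\sup_L\EE_{x\in X}|A_{\kappa_L(w-1)}(x,y)|\lesssim J^{-c}+M_{\mathrm{HL}}\big(\Theta(X,\cdot,y)^{1/2}\big)(X+Y).
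\]
Apply the $L^2$ bound for the Hardy--Littlewood maximal function $M_{\mathrm{HL}}$ in $Y$, with $X$ and $y\bmod V$ fixed.
\end{proof}

\subsection{Conclusion: Passing to Arrays}
Put $s:=\lfloor(\log J)^{1/3}\rfloor$, and let $i(x,y)$ maximize $|A_{\phi_{L_i}(w-1)}(x,y)|$. For each row of each block, take quantiles of $i$. This gives a list of $O(s^4)$ indices, including $i_{\max}$, such that each gap in the list contains $i(x,y)$ for at most a proportion $s^{-4}$ of the row. Do the same for the columns. Let $i'(x,y)$ be the least index $\ge i(x,y)$ that lies in the list of the row or of the column.

By Lemma \ref{l:row}, the points with $i=i'$ contribute $O(s^4J^{-c})$, and the same bound holds for the mean of $|A_{\Phi_{L_{i'}}(w-1)}|$. It therefore suffices to prove that
\begin{equation}\label{e:arraygoal}
\EE_{x,y}\one_{i<i'}|A_{(\phi_{L_i}-\Phi_{L_{i'}})w}|\lesssim s^{-c},
\end{equation}
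together with the same estimate for the weight $1$.

Take the array of Lemma \ref{l:array}; for the weight $1$, take independent uniform variables instead. Let $x_0,y_0$ be uniform modulo $V$, independent of each other and of the array. Define $z_0,\xi_a,\eta_b\in[0,V)$ by
\[
z_0\equiv x_0+y_0,\qquad\xi_a\equiv x_0-x_a,\qquad\eta_b\equiv y_0-y_b.
\]
The entry $(a,b)$ in the block $(X,Y)$ is the point $(VX+\xi_a,VY+\eta_b)$, together with the progression
\[
v=Vv'+z_0-\xi_a-\eta_b\equiv x_a+y_b\pmod V.
\]
For each $(a,b)$, the point is uniform in the block. The residue class is independent of it and has density $w$. So the left side of \eqref{e:arraygoal} is at most the expected value of $\one_{i<i'}$ times the modulus of the normalized average along this progression. Up to a negligible error, that average is
\[
A_{\phi_{L_i/V}-\Phi_{L_{i'}/V}}(f_b,g_a)(X,Y),
\]
where
\[
f_b(X,Y):=f(VX+z_0-\eta_b,VY+\eta_b),\qquad g_a(X,Y):=g(VX+\xi_a,VY+z_0-\xi_a).
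\]
The point of the construction is that $f_b$ does not depend on $a$, and $g_a$ does not depend on $b$.

Suppose that the intervals $[i,i')$ of two entries in one row intersect. Then their indices $i$ lie in the same gap of the row's list. Given $\eta_b$, let $\pi$ be the proportion of the row that belongs to a given gap. By Parseval's identity and Lemma \ref{l:array}, both entries belong to it with probability at most $\pi^2+3J^{-1/8}\pi$. Sum over gaps and pairs, and argue likewise for columns. In each block, some such intersection occurs with probability
\[
O\big(s^3(s^{-4}+J^{-1/8})\big)=O(1/s).
\]

For each realization of the array, discard the blocks where an intersection occurs. The averages along progressions are bounded, so this costs $O(1/s)$ in expectation. Proposition \ref{p:jump}, with $R=1$, bounds the rest by $O(s^{-c})$. This proves \eqref{e:arraygoal} and Proposition \ref{p:small}. \qed

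\section{The Remaining Case: Large Primes}\label{s:large}

For a weight $w$, define
\[
\mathcal V(w)^2:=\sup\sum_j\|A_{(\phi_{L_j}-\phi_{L_{j+1}})w}\|_{L^2}^2.
\]
The supremum is over systems, functions, and sequences with $L_{j+1}\ge\lambda L_j$ and $J^{0.98}\le\log L_j\le J$. Each such sequence has $O(J)$ terms. With negligible error, we normalize each $\phi_L$ to have sum exactly one.

\subsection{Square-Free Moduli}

\begin{proposition}\label{p:var}
We have $\mathcal V(1)^2\lesssim\log J$. If $w$ is a sum of $w_q$ over any set of square-free $1<q\le K$ with no prime factor $p\le Q$, then $\mathcal V(w)^2\lesssim J^{-1/25}$.
\end{proposition}

\begin{proof}
\emph{Step 1: A random modulus.} Select each prime $Q<p\le K$ independently with probability $\pi_p:=\min(1,J^{0.9}/p)$. Let $\mathbf m$ be the product of the selected primes, replaced by $1$ if it exceeds $\exp(J^{0.95})$. The logarithm of the product has expectation $J^{0.9+o(1)}$. This remains true conditionally on selecting all the primes of a given $q\le K$. By Markov's inequality, for $q$ as in the statement,
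\begin{equation}\label{e:random}
\PP(q\mid\mathbf m)\ge\frac12\prod_{p\mid q}\pi_p\ge J^{1/2}\|\widehat{w_q}\|_\infty^2.
\end{equation}

Write $w(u)w(u+t)=\sum_\theta R_\theta(t)e(\theta u)$, so that $R_0(t)=\sum_\alpha|\widehat w(\alpha)|^2e(\alpha t)$. We now \emph{redefine}
\[
R_0(t):=J^{-1/2}\,\EE\,\mathbf m\one_{\mathbf m\mid t}=J^{-1/2}\sum_\alpha\PP(q_\alpha\mid\mathbf m)e(\alpha t).
\]
By \eqref{e:random}, this adds a positive definite function of $t$. For a kernel $k(u,t)$, with Fourier transform $\widehat k(\xi,t)$ in $u$, put
\[
\mathcal Q[k]:=\sum_t\sum_\theta R_\theta(t)\int\widehat k(\xi+\theta,t)\,d\mu_t(\xi).
\]
By \eqref{e:spec} and the Schur product theorem, $\mathcal Q[k]\ge0$ whenever $k(u,u'-u)$ is a positive semidefinite kernel in $(u,u')$. For the same reason,
\[
\|A_{\kappa w}\|_{L^2}^2\le\mathcal Q[\kappa(u)\kappa(u+t)]
\]
for real $\kappa$. For the weight $1$ we simply take $R_0=1$.

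\emph{Step 2: Telescoping.} Put $B:=J^{10}$ and
\[
\Omega_L(u,t):=\big(\gamma^{B^2L^2}(u)\gamma^{B^2L^2}(u+t)\big)^{1/2}=e^{-t^2/(16B^2L^2)}\gamma^{B^2L^2}(u+t/2).
\]
Let $e_L$ be the two-sided geometric distribution with $\widehat{e_L}(\xi)=(1+L^2\sin^2\pi\xi)^{-1}$. Set $\mathcal N(L):=\mathcal Q[e_L(t)\Omega_L]\ge0$.

Let $L<L'$ be consecutive scales. Put $\kappa:=\phi_L-\phi_{L'}$ and $\tilde\kappa(t):=\sum_u\kappa(u)\kappa(u+t)$. Since $|\widehat\kappa|^2\le C(\widehat{e_L}-\widehat{e_{L'}})$, positivity gives
\[
\mathcal Q[\tilde\kappa\,\Omega_{L'}]\le C\mathcal Q[(e_L-e_{L'})\Omega_{L'}].
\]
Consequently
\begin{equation}\label{e:tele}
\|A_{\kappa w}\|_{L^2}^2\le C\big(\mathcal N(L)-\mathcal N(L')\big)+|\mathcal Q[k_1]|+C|\mathcal Q[k_2]|,
\end{equation}
where
\[
k_1:=\kappa(u)\kappa(u+t)-\tilde\kappa(t)\Omega_{L'},\qquad k_2:=e_L(t)(\Omega_{L'}-\Omega_L).
\]
Both kernels have almost zero sum in $u$, are essentially supported on $|u|\lesssim BL'$, and are smooth at scale $L$. Precisely,
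\begin{equation}\label{e:k}
|\widehat{k_i}(\xi,t)|\lesssim\rho(t)\Big(\big(\widehat{\gamma^{b}}-\widehat{\gamma^{b'}}\big)(\xi)+B^{-1}(1+L\|\xi\|)^{-2}\Big),
\end{equation}
where
\[
b:=(L/B)^2,\qquad b':=(B^2L')^2,\qquad\rho:=\sum_{l\ge0}2^{-l}\big(\gamma^{4^lL^2}+\gamma^{4^l(L')^2}\big).
\]
For $\|\xi\|\le1/(B^2L')$ this follows from the value at zero and the mean value theorem. For $\|\xi\|\ge B/L$ it follows by summation by parts. In between, $\widehat{\gamma^b}-\widehat{\gamma^{b'}}\gtrsim1$.

\emph{Step 3: Summation.} Fix $\epsilon=\alpha=10^{-3}$. Lemma \ref{l:moment}(a) gives $\mathcal N(L)\lesssim J^{-1/4}$, which bounds the telescoping part of \eqref{e:tele}. It also disposes of the last term of \eqref{e:k}. With a large moment, it further lets us assume that
\[
|R_\theta(t)|\le J^\epsilon q_\theta^{-(1-\epsilon)/2}\qquad\text{for all }\theta\ne0,
\]
as the other values of $t$ contribute $O(J^{-2})$ for each pair $L<L'$.

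The intervals $[b,b']$ split into $O(\log J)$ families of disjoint intervals. For each family and each Gaussian in $\rho$, the remaining sum is bounded by sums of the type in Lemma \ref{l:MF}, for $(f,T,U)$ and for $(\bar g,S,U)$. There are four ranges of $\theta$.
\begin{itemize}
\item If $\theta=0$, apply the lemma with $\Gamma=\{0\}$ and with $T^{\mathbf m}$ or $S^{\mathbf m}$. The contribution is $O(J^{-1/2})$.
\item If $1<q_\theta\le J^{1.1}$, then $q_\theta$ is a prime above $J^{0.6}$, and it divides $\mathbf m$ with probability at least $\frac12J^{-0.2}$. Apply the lemma to the group $\frac1{\mathbf m}\Z/\Z$ and take expectations. The contribution is $O(J^{-0.3+0.2+2\epsilon})$.
\item If $J^{1.1}<q_\theta\le J^3$, use the general case of the lemma, with $|\Gamma|\le J^6$. The contribution is $O(J^{-0.55+2\epsilon+0.5+3\alpha})$.
\item If $q_\theta>J^3$, then $|R_\theta|\le J^{-1.4}$. Estimating each pair $L<L'$ separately gives $O(J^{-0.4})$.
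\end{itemize}
The total is $O(J^{-0.045}\log J)$. For the weight $1$ only $\theta=0$ occurs, $\mathcal N\lesssim1$, and the total is $O(\log J)$.
\end{proof}

\subsection{Powerful Moduli and the Proof of Proposition \ref{p:large}}
Let $u$ range over the powerful numbers up to $K$ with no prime factor $p\le Q$. Then
\[
w^\flat-1=\sum_uw_u\,w^{(u)}+w^{\mathrm{pow}},\qquad w^{\mathrm{pow}}:=\sum_{u>1}w_u,
\]
where each $w^{(u)}$ is as in Proposition \ref{p:var}, with moduli coprime to $u$. By Lemma \ref{l:local},
\begin{equation}\label{e:pow}
\sum_u\|w_u\|_1\le J^{o(1)},\qquad\sum_{(u,u')>1}\|w_u\|_1\|w_{u'}\|_1\le J^{o(1)}\sum_{p>Q}p^{-2}\le J^{-1/2}.
\end{equation}

We claim that $\mathcal V(w^{\mathrm{pow}})^2\lesssim J^{-0.1}$ for scales with $\log L\ge2J^{0.98}$. Expand each square as a sum over $u,u'>1$. For the pairs with a common factor, use Cauchy--Schwarz, pass to progressions modulo $u$ and $u'$, and apply the bound for $\mathcal V(1)$. By \eqref{e:pow}, they contribute $O(J^{-1/2}\log J)$.

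The coprime pairs give a sum of the type in Lemma \ref{l:moment}(a). Each of its frequencies has a denominator divisible by the squares of two distinct primes above $Q$, so $H(\theta)\ge J^{1.2}$. As in the proof of Corollary \ref{c:single}, these pairs contribute $O(J^{-1.1})$ for each pair of consecutive scales. The claim follows.

Finally, split the scales into dyadic blocks of indices, as in the Rademacher--Menshov argument. For any weight $w$ and any admissible sequence of scales this gives
\[
\Big\|\max_j|A_{\phi_{L_j}w}|\Big\|_{L^2}\lesssim\|A_{\phi_{L_1}w}\|_{L^2}+\log J\cdot\mathcal V(w).
\]
For $w=w^{(u)}$ and $w=w^{\mathrm{pow}}$, the right side is $O(J^{-c})$, by Corollary \ref{c:single} and the bounds just proved. By \S\ref{ss:red}, the periodic factors $w^{[W]}w_u$ and $w^{[W]}$ cost $\|w_u\|_1$ and $1$ respectively. Summing over $u$ with \eqref{e:pow} proves Proposition \ref{p:large}, and with it Theorem \ref{t:main}. \qed

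\end{document}
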